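# White's conjecture for regular matroids, and a reduction of the quadratic conjecture to three bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove White's basis exchange conjecture, in its strongest form, for all regular matroids. We also show that the quadratic White conjecture for arbitrary matroids is equivalent to its degree-three case. The method extends to a class of polymatroids closed under products. In particular, it proves the conjecture of Hibi and Seyed Fakhari on toric ideals of bounded powers of edge ideals.

## 1. Introduction

We identify an element of a finite set $E$ with its unit vector in $\mathbb Z^E$, and a subset with its indicator vector. Let $\mathcal B\subset\mathbb Z^E$ be the set of bases of a matroid or of a discrete polymatroid. Its *toric ideal* $J_{\mathcal B}$ is the kernel of $K[z_b:b\in\mathcal B]\to K[t_e:e\in E]$, $z_b\mapsto t^b$, where $K$ is a field.

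A *symmetric exchange* replaces a pair of bases $(a,b)$ by a pair of bases $(a-i+j,\ b+i-j)$, where $a_i>b_i$ and $a_j<b_j$. For every $i$ with $a_i>b_i$, such a $j$ exists [HH, Theorem 4.1]. Each symmetric exchange gives a quadratic binomial in $J_{\mathcal B}$.

In 1980 White [Wh] made three conjectures about matroids, in decreasing order of strength.

1. Any two sequences of $k$ bases with the same sum are connected by symmetric exchanges.
2. $J_{\mathcal B}$ is generated by symmetric exchange binomials.
3. $J_{\mathcal B}$ is generated by quadrics.

Herzog and Hibi [HH] extended (2) to polymatroids. Hibi and Seyed Fakhari [HS1] studied the polymatroids that arise from bounded powers of edge ideals. They state (2) for these polymatroids as a goal of their project [HS2, Conjecture 1.3].

### Previous results

Statement (2) is known for the following classes:

- graphic matroids, and hence cographic matroids [Bl];
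- a class of frame matroids [Mc];
- matroids of rank three [Ka];
- sparse paving matroids [Bo] and paving matroids [YY];
- strongly base orderable matroids [LM];
- products of polymatroids with the strong exchange property [Ni].

For regular matroids, Bérczi, Mátravölgyi and Schwarcz [BMS] proved (1) for sequences of length two. For arbitrary matroids, Lasoń [Las] bounded the degrees of the generators by a function of the rank.

In 2026 Larson [Lar] disproved (1) and (2) with a binary matroid of rank nine. The Gröbner basis strengthening of (3) also fails [G1, G2]. Statement (3) is listed as open in [Lar]. We have not been able to consult the very recent preprint [X].

### New results

**Theorem A.** *Let $M$ be a regular matroid. For every $k$, any two ordered sequences of $k$ bases of $M$ with the same sum are connected by symmetric exchanges. In particular, the toric ideal of $M$ is generated by symmetric exchange binomials.*

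By Larson's example, "regular" cannot be weakened to "binary".

**Theorem B.** *If the toric ideal of a matroid $M$ has a minimal generator of degree $k+1\ge4$, then the toric ideal of some principal single-element extension of $M$ has a minimal generator of degree $k$. Consequently, for each $r$ the following are equivalent.*

1. *Every matroid of rank $r$ has a toric ideal generated by quadrics.*
2. *For every matroid of rank $r$ on $3r$ elements, any two partitions into three bases are joined by a chain of such partitions in which consecutive ones share a basis.*

*The same equivalence holds within the matroids representable over any given infinite field.*

A matroid is *strongly base orderable* if any two bases $B_1,B_2$ admit a perfect matching between $B_1\setminus B_2$ and $B_2\setminus B_1$ such that swapping any set of matched pairs gives two bases.

**Theorem C.** *Let $M$ be a direct sum of regular matroids and strongly base orderable matroids, and let $\pi:E(M)\to\{1,\dots,n\}$ be any map. The toric ideal of the polymatroid*
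$$\Big\{\prod_{e\in B}x_{\pi(e)}: B\text{ a basis of }M\Big\}$$
*is generated by symmetric exchange binomials. In particular, the conjecture of Hibi and Seyed Fakhari holds for every graph and every bound $\mathfrak c$.*

The class in Theorem C is closed under products of sets of monomials.

All three theorems rest on one exchange property. Let $k\mathcal B$ denote the set of sums of $k$ bases. A *root* is a vector $f-e$ with $e\neq f$ in $E$. For $k\ge2$, consider:

> **$(S_k)$** If $x,x'\in k\mathcal B$ differ by a root, there is a basis $b$ with $x-b,\ x'-b\in(k-1)\mathcal B$.

Section 2 shows that $(S_2)$, a statement about only two bases, excludes minimal generators of every degree above two. Section 3 proves Theorem B. Section 4 proves $(S_2)$ for regular matroids, and Section 5 proves Theorem C.

We use several known ideas. Chains of decompositions that share a basis are used by Blasiak [Bl]. Lemma 2.1 is a version of the known description of edges of matroid intersection polytopes; see [FT]. Seymour's decomposition theorem was applied to pairs of bases in [BMS]. The two-matchings argument in Section 5 is adapted from [LM].

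## 2. From two bases to all degrees

A *decomposition* of $x\in k\mathcal B$ is a multiset of $k$ bases with sum $x$. Consider:

> **$(Q_k)$** Any two decompositions of the same $x\in k\mathcal B$ are joined by a chain of decompositions in which consecutive ones share a basis.

The degree-$k$ part of $J_{\mathcal B}$ is spanned by binomials. The subspace generated in lower degrees is spanned by those binomials whose two terms share a variable. Hence $(Q_k)$ holds if and only if $J_{\mathcal B}$ has no minimal generator of degree $k$.

An *integral base polytope* is a set
$$\{y\in\mathbb R^E: y(X)\le\rho(X)\text{ for all }X\subseteq E,\ \ y(E)=\rho(E)\},$$
where $\rho$ is integer-valued and submodular, and $\rho(\emptyset)=0$. The polytope $P=\operatorname{conv}\mathcal B$ is one, and its set of lattice points is $\mathcal B$. We use the following standard facts [Ed; Fu, §§3–4].

**(P1)** Integral base polytopes are closed under products, Minkowski sums, negation, integer translation, and nonempty intersection with integer boxes. A lattice point of a Minkowski sum of them is a sum of lattice points of the summands. In particular, $kP\cap\mathbb Z^E=k\mathcal B$.

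**(P2)** The intersection of two integral base polytopes has integer vertices.

**(P3)** Each face of an integral base polytope is a product $\prod_jF_j$ over a partition of $E$ into *blocks* $E_j$. Here $F_j\subset\mathbb R^{E_j}$ is an integral base polytope of dimension $|E_j|-1$.

Let $A$ be an integral base polytope. Call a pair of lattice points $(x,x')$ an *$A$-step* if they lie in a common face of $A$ on each of whose blocks $x'-x$ restricts to zero or a root.

**Lemma 2.1.** *Let $A,A'$ be integral base polytopes. Any two lattice points of $A\cap A'$ are joined by a chain of $A$-steps inside $A\cap A'$.*

*Proof.* Cut $A\cap A'$ into cells $A\cap A'\cap C$, where $C$ runs over the integer unit cubes. By (P1) and (P2), the vertices of a cell are exactly its lattice points, and two cells that meet share a lattice point. Since $A\cap A'$ is connected, it suffices to show that every edge $[x,x']$ of a cell is an $A$-step.

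Let $F$ and $F'$ be the faces of $A$ and $A'\cap C$ that contain the midpoint of this edge in their relative interiors. The edge is $F\cap F'$, and the direction spaces of $F$ and $F'$ meet in the line spanned by $x'-x$.

Form a bipartite multigraph whose vertices are the blocks of $F$ and the blocks of $F'$. Each element of $E$ is an edge joining the two blocks that contain it. By (P3), the intersection of the two direction spaces is the cycle space of this graph. It is one-dimensional, so the $\{0,\pm1\}$-vector $x'-x$ is supported on a single cycle and alternates in sign along it. On each block it is therefore zero or a root. ∎

**Lemma 2.2.** *Assume $(S_k)$. If $(x,x')$ is a $kP$-step, there is a basis $b$ such that $(x-b,x'-b)$ is a $(k-1)P$-step.*

*Proof.* Let the face $kF=\prod_j kF_j$ witness the step. Let $\alpha_j$ be the restriction of $x'-x$ to $E_j$, extended by zero. The product structure gives $x+\alpha_j\in kF$.

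For each $j$, choose a basis $b_j$ with $x-b_j,\ x+\alpha_j-b_j\in(k-1)\mathcal B$. This uses $(S_k)$ if $\alpha_j\ne0$, and any decomposition of $x$ otherwise. Since $kF$ is a face, $b_j$ lies in $F$ and both differences lie in $(k-1)F$.

Let $b$ agree with $b_j$ on $E_j$ for every $j$. Then $b\in F$ and $x-b,\ x'-b\in(k-1)F$. ∎

**Proposition 2.3.** *For $k\ge2$, $(S_k)$ implies $(Q_{k+1})$.*

*Proof.* Let $x\in(k+1)\mathcal B$. The lattice points of $kP\cap(x-P)$ are the vectors $x-b$, where $b$ occurs in a decomposition of $x$.

Suppose that two of them, $x-b$ and $x-b'$, form a $kP$-step. Lemma 2.2 gives a basis $b''$ and decompositions $\{b,b'',\dots\}$ and $\{b',b'',\dots\}$ of $x$. Thus every decomposition containing $b$ is joined to every decomposition containing $b'$. Lemma 2.1 completes the proof. ∎

**Proposition 2.4.** *$(S_2)$ implies $(S_k)$ for every $k\ge2$. Hence $(S_2)$ implies $(Q_k)$ for every $k\ge3$.*

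*Proof.* Let $x$ and $x'=x-e+f$ lie in $k\mathcal B$. Add two coordinates $\sigma,\tau$, and consider the integral base polytopes
$$A=2P+[0,\sigma-\tau],\qquad A'=x-(k-2)P+[0,\sigma-e]+[0,f-\tau].$$
Their intersection consists of the points $y+t(\sigma-\tau)$ with
$$0\le t\le1,\qquad y\in2P,\qquad x+t(f-e)-y\in(k-2)P.$$

It contains lattice points with $t=0$ and with $t=1$. By Lemma 2.1, it contains an $A$-step $(y,\ y'+\sigma-\tau)$ from $t=0$ to $t=1$. As $A$ is the product of $2P$ and a segment, $(y,y')$ is a $2P$-step.

Lemma 2.2 gives a basis $b$ with $y-b,\ y'-b\in\mathcal B$. Since $x-y$ and $x'-y'$ lie in $(k-2)\mathcal B$, this $b$ is the basis required by $(S_k)$. The second assertion follows from Proposition 2.3. ∎

## 3. Proof of Theorem B

Suppose that $M$ fails $(Q_{k+1})$, where $k\ge3$. By Proposition 2.3, it fails $(S_k)$ for some $x$ and $x'=x-e+f$.

Let $M^+$ be obtained by adding an element $g$ freely to the flat spanned by $e$ and $f$. Its bases are those of $M$, together with the sets $I+g$ for which $I+e$ or $I+f$ is a basis of $M$. This extension preserves the rank, and it preserves representability over an infinite field.

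Each decomposition of $x-e+g$ in $M^+$ has the form $\{I+g,B_2,\dots,B_k\}$. Say that it has *type $e$* if $I+e$ is a basis, and *type $f$* if $I+f$ is a basis. Every decomposition has a type, and both types occur.

No decomposition has both types, since $B_2$ would then satisfy $(S_k)$ for $x,x'$. So decompositions of different types cannot share $I+g$. They cannot share a basis of $M$ either, since that basis would satisfy $(S_k)$ for $x,x'$. Hence $M^+$ fails $(Q_k)$. This proves the first assertion.

Clearly (1) implies (2). If (1) fails, iteration gives a matroid of rank $r$ that fails $(Q_3)$ at some vector $x$. Replace each element $h$ by $x_h$ parallel copies. The resulting matroid has $3r$ elements. Its partitions into three bases map onto the decompositions of $x$, and this map preserves the sharing of a basis. So (2) fails. ∎

## 4. Regular matroids

**Theorem 4.1.** *Every regular matroid satisfies $(S_2)$.*

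*Proof of Theorem A from Theorem 4.1.* The case $k=2$, for ordered pairs, is the main theorem of [BMS]. In particular, any two terms of a sequence can be transposed by symmetric exchanges. For $k\ge3$, Proposition 2.4 reduces the problem to two sequences that share a basis. Move that basis to the same position in both sequences and apply induction on $k$. ∎

The rest of this section proves Theorem 4.1.

### 4.1 Preliminaries

An *instance* is a tuple $(M,x,e,f)$ with $e\ne f$ such that $x$ and $x'=x-e+f$ are both sums of two bases. Put $H=x-e$. A *solution* is an expression
$$H=I+B\quad\text{such that}\quad I+e,\ \ I+f,\ \ B\ \text{ are bases}.$$
Property $(S_2)$ says that every instance has a solution.

There are two symmetries. We may interchange $(x,e)$ with $(x',f)$. We may also pass to the dual instance $(M^*,2E-x',e,f)$, whose solutions are the pairs $(E-I-e-f,\ E-B)$.

Let $r$ be the rank function of $M$, and put
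$$s(X)=2r(X)-x(X),\qquad s'(X)=2r(X)-x'(X).$$
By (P1), an integer vector $x$ is a sum of two bases exactly when $s\ge0$ and $s(E)=0$. A set $X$ is *tight* for $x$ if $s(X)=0$, and tight for $x'$ if $s'(X)=0$.

**Traces.** Represent $M$ over $\mathbb F_2$ and let $E=E_1\sqcup E_2$. Put $V_i=\langle E_i\rangle$ and $\Lambda=V_1\cap V_2$. Call $A\subseteq E_i$ *admissible* if it is independent and $\langle A\rangle+\Lambda=V_i$. Its *trace* is $\operatorname{tr}A=\langle A\rangle\cap\Lambda$, of dimension $|A|-r(E_i)+\dim\Lambda$. For $A_i\subseteq E_i$, linear algebra gives
$$A_1\cup A_2\text{ is a basis}\iff A_1,A_2\text{ are admissible and }\Lambda=\operatorname{tr}A_1\oplus\operatorname{tr}A_2.\tag{1}$$

The nonzero vectors of $\Lambda$ are its *points*. Let $M_i$ be the binary matroid consisting of $E_i$ and one new element for each point. Criterion (1) also applies to $M_i$, with the points as the second side.

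We use the following results of Seymour [Se]; see also [Ox, Chapter 13].

**(R1)** A 3-connected regular matroid is graphic, is cographic, is isomorphic to $R_{10}$, or has a partition with $|E_1|,|E_2|\ge6$ and $\dim\Lambda=2$.

**(R2)** The matroids $M_i$ are isomorphic to minors of $M$ if $M$ is connected, $\dim\Lambda=1$ and $|E_1|,|E_2|\ge2$. The same holds if $M$ is 3-connected, $\dim\Lambda=2$ and $|E_1|,|E_2|\ge4$.

We also use that a $\Delta$–$Y$ exchange preserves regularity, and that the automorphism group of $R_{10}$ is doubly transitive [Ox, §11.5 and Appendix].

A *Laman graph* has $n\ge2$ vertices and $2n-3$ edges, and every set of $m\ge2$ vertices spans at most $2m-3$ edges.

**Lemma 4.2.** *Let $H$ be a Laman graph, and let each of $e,f$ be a pair of distinct vertices. The edges of $H$ can be partitioned into a spanning tree and a spanning two-component forest that separates both pairs.*

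*Proof.* We use induction on $n$, the case $n=2$ being trivial. For $n\ge3$, all degrees are at least two.

Suppose that $v$ has degree two, with neighbours $a\ne b$. Then $H-v$ is a Laman graph. If $va\notin\{e,f\}$, replace $v$ by $a$ in both pairs and apply induction. Then add $va$ to the forest and $vb$ to the tree. The case $vb\notin\{e,f\}$ is symmetric.

If instead $\{e,f\}=\{va,vb\}$, split $H-v$ into a tree $T$ and a forest $F$ that separates $a$ from $b$. Take the tree $F+va+vb$, and the forest consisting of $T$ and the isolated vertex $v$.

Finally, suppose that all degrees are at least three. Since $\sum_v(4-\deg v)=6$, at least six vertices have degree three. Choose one, $v$, that lies in neither pair. By Laman's reduction lemma [Lam], its neighbours can be labelled $a,b,c$ so that $H-v+ab$ is a Laman graph. Apply induction to this graph. Replace $ab$ by the path $avb$ in the part that contains it, and add $vc$ to the other part. ∎

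### 4.2 A minimal counterexample

Let $(M,x,e,f)$ be an instance with no solution, with $M$ regular and $|E|$ minimal. An element $h\ne e,f$ can be deleted if $x_h=0$ and contracted if $x_h=2$. Hence $x_h=1$ for all $h\ne e,f$.

**Claim 1.** *No nonempty proper subset of $E$ is tight for both $x$ and $x'$. In particular, $M$ is connected.*

*Proof.* Such a set $X$ contains both of $e,f$ or neither. Both $x$ and $x'$ restrict to sums of two bases of $M|X$ and of $M/X$. Solve the instance on the minor containing $e,f$, and add any decomposition on the other minor. This gives a solution for $M$. The last assertion holds because a separator is tight for both vectors. ∎

**Claim 2.** *No set $X$ with $2\le|X|\le|E|-2$ is tight for $x$ or for $x'$.*

*Proof.* By symmetry, suppose that $X$ is tight for $x$. By Claim 1, $e\in X$, $f\in Y:=E\setminus X$, and $s'(X)=1$. So we can write $x'=B_1+B_2$, where $B_2\cap X$ has size $r(X)$ and $I_0=B_1\cap X$ has size $r(X)-1$.

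Choose $u\in X\setminus\operatorname{cl}(I_0)$ and put $N=(M/I_0)|(Y+u)$. Then $N/u=M/X$. Both
$$x|_Y+2u\qquad\text{and}\qquad x|_Y+u+f=(B_1\cap Y)+\big((B_2\cap Y)+u\big)$$
are sums of two bases of $N$. By minimality, this instance has a solution. It gives bases $J,J'$ of $M/X$ such that $J+J'=x|_Y$ and $I_0+J+f$ is a basis of $M$.

Now put $N'=(M/J)|(X+f)$. Then $N'\setminus f=M|X$, and $I_0+f$ is a basis of $N'$. Both
$$x|_X\qquad\text{and}\qquad x|_X-e+f=(I_0+f)+(B_2\cap X)$$
are sums of two bases of $N'$. By minimality, this instance has a solution $(I,B)$. Then $(I+J,\ B+J')$ solves the original instance. ∎

So the only nonempty proper sets that can be tight for $x$ are $\{e\}$ and $E-f$. For $x'$ they are $\{f\}$ and $E-e$.

**Claim 3.** *$M$ is 3-connected.*

*Proof.* Let $(E_1,E_2)$ be a 2-separation, and let $p$ be the point of $\Lambda$. We have $s(E_1)+s(E_2)=s'(E_1)+s'(E_2)=2$. By Claim 2, all four terms equal one. So $e$ and $f$ lie on the same side, say $E_1$.

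Every decomposition of $x$ or $x'$ splits $E_2$ into admissible sets with traces $\Lambda$ and $0$. These are also the traces of $\{p\}$ and $\emptyset$. By (1), $(M_1,\ x|_{E_1}+p,\ e,f)$ is an instance, and any solution of it lifts to $M$. It has a solution by (R2) and minimality. ∎

**Claim 4.** *$M$ is not graphic, not cographic, and not $R_{10}$.*

*Proof.* By Claim 1, $H(X)\le2r(X)-1$ for all nonempty $X$, with equality for $X=E$. If $M$ is graphic, $H$ is therefore a Laman graph, and Lemma 4.2 gives a solution. Duality handles the cographic case.

If $M=R_{10}$, then $x_e+x_f=2$, and by symmetry we may assume $x=E$. Partition $E$ into bases $B_1,B_2$. Choose $e'\in B_1$ and $f'\in B_2$ such that $B_1-e'+f'$ is a basis. An automorphism taking $(e',f')$ to $(e,f)$ gives a solution. ∎

From now on we consider partitions with $\dim\Lambda=2$ and $|E_1|,|E_2|\ge5$. The three points of $\Lambda$ are denoted $a,b,c$. By (R2), each $M_i$ is regular. It has fewer elements than $M$, so it satisfies $(S_2)$.

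We have $s(E_1)+s(E_2)=4$. For $X\subseteq E_i$, put $d(X)=\dim(\langle X\rangle\cap\Lambda)$. With $j=3-i$,
$$s(X\cup E_j)=s(X)+s(E_j)-2d(X)\ge0.\tag{2}$$
The same holds for $s'$.

**Claim 5.** *Let $z\in\{0,1,2\}^{\{a,b,c\}}$ have coordinate sum $s(E_i)$. Suppose that $s(X)\ge z_u$ whenever $X\subseteq E_i$ spans the point $u$. Then $x|_{E_i}+z$ is a sum of two bases of $M_i$. The same holds with $x',s'$ in place of $x,s$.*

*Proof.* The total sum is $2r(E_i)$. It remains to check the rank inequality for each set $X\cup Z$ with $X\subseteq E_i$ and $Z\subseteq\{a,b,c\}$. For $|Z|\le1$ it follows from the hypotheses. For $|Z|\ge2$ the rank is $r(X)+2-d(X)$, so the slack is at least $s(X)+4-2d(X)-s(E_i)$. This is nonnegative by (2). ∎

### 4.3 When $e$ and $f$ lie on the same side

**Claim 6.** *There is no partition with $\dim\Lambda=2$, $|E_1|,|E_2|\ge5$ and $e,f\in E_1$.*

*Proof.* By Claim 2, $s(E_2)=s'(E_2)\in\{1,2,3\}$. Duality replaces this number by $4-s(E_2)$, so we may assume that it is $1$ or $2$. No nonempty subset of $E_2$ is tight.

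*Suppose $s(E_2)=1$.* Every decomposition of $x$ or $x'$ splits $E_2$ into admissible sets whose traces are $\Lambda$ and a point.

Each of the three points arises from some such splitting of $E_2$. Indeed, by Claim 5, $E_2+a$ and $E_2+b$ are sums of two bases of $M_2$. A solution of this instance splits $E_2$ with traces $c$ and $\Lambda$. The other two points are symmetric.

So $E_2$ and the triangle $\{a,b,c\}$ admit the same pairs of traces. By (1), $(M_1,\ x|_{E_1}+a+b+c,\ e,f)$ is an instance, and its solution lifts to $M$.

*Suppose $s(E_2)=2$.* Then $s(X)\ge d(X)$ for all $X\subseteq E_2$. For $d(X)=1$ this holds because $X$ is not tight, and for $d(X)=2$ it follows from (2). Apply the matroid partition theorem to $M|E_2$ and $M_2/\{a,b,c\}$. It gives $E_2=I\sqcup B$, with $I,B$ admissible, $\operatorname{tr}I=0$ and $\operatorname{tr}B=\Lambda$.

We next find a splitting whose traces are two distinct points. Represent $M_2$ over $\mathbb Q$, and let $L$ be the span of $a,b,c$. Let $\theta$ be the projection onto $L$ along $\langle I\rangle$. Let $\varphi_h$, for $h\in B$, be the coordinate functionals of the basis $B$. Every $v\in L$ satisfies $v=\sum_h\varphi_h(v)\theta(h)$. Taking the matrix trace of this identity on $L$ gives
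$$\sum_{h\in B}\varphi_h(\theta(h))=2.$$

Choose $h$ with $\varphi_h(\theta(h))\ne0$. Then $I+h$ spans a hyperplane that meets $L$ in $\langle\theta(h)\rangle$, while $B-h$ spans a hyperplane that misses $\theta(h)$. Both sets are admissible. As $M_2$ is binary, each spans exactly one of $a,b,c$, and these two elements $p,q$ are distinct.

No tight subset $X$ of $E_1$ spans a point. Otherwise $X$ would be a singleton, and (2) would make $X\cup E_2$ tight, contrary to Claim 2. By Claim 5, $(M_1,\ x|_{E_1}+p+q,\ e,f)$ is an instance. Its solution splits $\{p,q\}$ with traces $\{p,q\}$ or $\{\Lambda,0\}$. Both are available on $E_2$, so the solution lifts to $M$. ∎

### 4.4 When $e$ and $f$ lie on opposite sides

By (R1) and Claims 3, 4 and 6, there is a partition with
$$\dim\Lambda=2,\qquad |E_1|,|E_2|\ge6,\qquad e\in E_1,\qquad f\in E_2.$$
Here $s(E_1)+s'(E_2)=3$, and both terms are positive. By symmetry, we may assume that
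$$s(E_1)=1,\qquad s(E_2)=3,\qquad s'(E_1)=s'(E_2)=2.$$

We need two observations in order to apply Claim 5.

**(i)** *No subset of $E_1$ or $E_2$ that is tight for $x$ or $x'$ spans a point.* Otherwise $e$ or $f$ lies in $\Lambda$. Moving that element to the other side gives a 3-separation, which is exact by Claim 3. This contradicts Claim 6.

**(ii)** *If $X\subseteq E_2$ spans a point, then $s(X)\ge2$.* Otherwise (2) shows that $d(X)=1$ and that $X\cup E_1$ is tight for $x$. Hence $X=E_2-f$ and $r(E_2-f)=r(E_2)-1$. Moving $f$ to $E_1$ again contradicts Claim 6.

Put $t_1=e$ and $t_2=f$. A *half-solution* on side $i$ is an expression $H|_{E_i}=I+B$ in which $I$, $I+t_i$ and $B$ are admissible. Exactly one of $\operatorname{tr}I$ and $\operatorname{tr}(I+t_i)$ is a point; call it $p$. The half-solution has *type* $(p;q)$ if $\operatorname{tr}B$ is a point $q$, and type $[p]$ otherwise. Counting dimensions gives these possibilities.

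| side | type | $\operatorname{tr}I$ | $\operatorname{tr}(I+t_i)$ | $\operatorname{tr}B$ |
|---|---|---|---|---|
| 1 | $(p;q)$ | $p$ | $\Lambda$ | $q$ |
| 1 | $[p]$ | $0$ | $p$ | $\Lambda$ |
| 2 | $(p;q)$ | $0$ | $p$ | $q$ |
| 2 | $[p]$ | $p$ | $\Lambda$ | $0$ |

Call $(p;q)$ and $(p';q')$ *compatible* if $p\ne p'$ and $q\ne q'$. Call $[p]$ and $[p']$ compatible if $p\ne p'$. No other types are compatible. By (1), a solution is the same as a pair of half-solutions, one on each side, with compatible types.

**Claim 7.** *For every ordering $u,v,w$ of the three points, each side has the following properties.*

- **(α)** *It has a type compatible with $(v;u)$ or with $[u]$.*
- **(β)** *It has a type compatible with $(u;v)$, with $(v;u)$, or with $[w]$.*
- **(γ)** *If it has type $[u]$, then it has a type compatible with $(u;v)$.*

*Proof.* For (α) and (β), we keep one side and replace the other by three elements. The new side has its own vector $H$ and its own distinguished element $t$.

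| property | side kept | new $H$ | new $t$ | all types of the new side |
|---|---|---|---|---|
| (α) | 1 | $\{u\}$ | $v$ | $(v;u),\ [u]$ |
| (α) | 2 | $\{u,v\}$ | $u$ | $(v;u),\ [u]$ |
| (β) | 2 | $\{u,v\}$ | $w$ | $(u;v),\ (v;u),\ [w]$ |
| (β) | 1 | $\{g,g_u,g_v\}$ | $g$ | $(u;v),\ (v;u),\ [w]$ |

In the first three rows the matroid is $M_1$ or $M_2$. These rows define instances by Claim 5 together with (i) and (ii).

In the last row, $g$ is a vector outside $V_1$, and $g_u,g_v$ are chosen so that $\{g,g_u,u\}$ and $\{g,g_v,v\}$ are triangles. The matroid on $E_1\cup\{g,g_u,g_v\}$ is obtained from $M_1$ by a $\Delta$–$Y$ exchange, so it is regular. We check that both required vectors are sums of two bases.

- A decomposition of $x$ has traces $\Lambda$ and a point on $E_1$. The three new elements split into a singleton with trace $0$ and a pair with any prescribed point as its trace. So $x|_{E_1}+g+g_u+g_v$ is a sum of two bases.
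- By Claim 5, $x'|_{E_1}+u+v$ is a sum of two bases of $M_1$. Replace $u,v$ by $g_u,g_v$, and add $g$ to both bases. This preserves traces, so $x'|_{E_1}+2g+g_u+g_v$ is a sum of two bases.

All four instances have fewer elements than $M$, so they have solutions. This proves (α) and (β).

For (γ), let $(I,B)$ have type $[u]$.

On side 1, both $I+u+v$ and $B$ are bases of $M_1$. Symmetric exchange of $v$ gives $h\in B$ such that $I+u+h$ and $B-h+v$ are bases. Since $\langle I+e\rangle=\langle I+u\rangle$, the pair $(I+h,\ B-h)$ is a half-solution. Its type $(p;q)$ has $p\ne u$ and $q\ne v$.

On side 2, both $B+u+v$ and $I+v$ are bases of $M_2$. Symmetric exchange of $u$ gives $h\in I$ such that $B+v+h$ and $I-h+u+v$ are bases. Since $\langle I-h+u\rangle=\langle I\rangle$, the set $I-h+f+u$ is also a basis. Hence $(I-h,\ B+h)$ is a half-solution whose type $(p;q)$ has $p\ne u$ and $q\ne v$. ∎

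*End of the proof of Theorem 4.1.* By assumption, no type of side 1 is compatible with a type of side 2. Call the types $(p;q)$ *pairs* and the types $[p]$ *brackets*. A pair is *diagonal* if $p=q$.

By (β) and (γ), for all $u\ne v$ each side has a pair compatible with $(u;v)$ or with $(v;u)$. The only diagonal pair with this property is $(w;w)$. So a side whose pairs are all diagonal has all three diagonal pairs. One of these is compatible with any given pair of the other side. Therefore both sides have non-diagonal pairs.

Suppose that one side has the non-diagonal pair $(v;u)$. By (α), the other side has $[v]$ or $[w]$. By (γ), it cannot have $[v]$. So it has $[w]$.

Thus both sides have brackets. Distinct brackets are compatible, so the two sides have the same unique bracket, say $[c]$. By the preceding paragraph, every non-diagonal pair on either side is $(a;b)$ or $(b;a)$. These two are compatible. After renaming, $(a;b)$ is therefore the only non-diagonal pair on either side.

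By (γ), side 1 has a pair compatible with $(c;b)$, and it must be $(a;a)$. By (α) with $v=a$ and $u=c$, side 2 has a pair compatible with $(a;c)$, and it must be $(b;b)$. But $(a;a)$ and $(b;b)$ are compatible, a contradiction. ∎

## 5. Polymatroids and bounded powers of edge ideals

**Lemma 5.1.** *A strongly base orderable matroid satisfies $(S_2)$ and the conclusion of Theorem A.*

*Proof.* A decomposition of $x\in2\mathcal B$ gives a perfect matching $\mu$ on $\{h:x_h=1\}$. Every proper two-colouring of $\mu$ gives an ordered decomposition of $x$. It is reached from the original one by swapping matched pairs one at a time.

Given two ordered decompositions of $x$, the union of their matchings is bipartite. A proper two-colouring of the union gives a decomposition reachable from both. This is the case $k=2$ of the conclusion of Theorem A.

Now let $x'=x-e+f\in2\mathcal B$ have a matching $\mu'$. A proper two-colouring of $\mu\cup\mu'$ gives decompositions $x=A+B$ and $x'=A'+B'$ that agree outside $\{e,f\}$. Either $x_e=2$ or $x'_e=0$. So the $e$-coordinates of $A'-A$ and $B'-B$ are $-1$ and $0$, say in this order. Since $|B'|=|B|$, we get $B'=B$. This proves $(S_2)$.

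The case $k\ge3$ now follows as in the proof of Theorem A. ∎

**Lemma 5.2.** *Let $(a,b)$ and $(a-i+j,\ b+i-j)$ be pairs of bases of a polymatroid, with $i\neq j$. They are linked by symmetric exchanges and their inverses.*

*Proof.* Put $d=a-b$. If $d_i\ge1$ and $d_j\le-1$, the move is a symmetric exchange. If $d_i\le1$ and $d_j\ge-1$, its inverse is one.

Otherwise, after interchanging $a$ with $b$ and $i$ with $j$ if necessary, we have $d_i\ge2$ and $d_j\ge0$. There is an $l$ with $d_l<0$ such that $(a-i+l,\ b+i-l)$ is a symmetric exchange of $(a,b)$. It is also a symmetric exchange of $(a-i+j,\ b+i-j)$, because the difference of that pair is positive at $j$ and negative at $l$. ∎

*Proof of Theorem C.* Property $(S_2)$ passes to direct sums, since $e$ and $f$ must lie in the same summand. The conclusion of Theorem A passes to direct sums by treating one summand at a time. So $M$ has both properties, and it satisfies every $(S_k)$ by Proposition 2.4.

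Extend $\pi$ linearly. Take two sequences of $k$ bases of the polymatroid with the same sum $v$, and lift them to sequences of bases of $M$. The two lifted sums are lattice points of
$$kP\cap\{y\ge0:\pi(y)=v\}.$$
The second set is a product of dilated simplices, so it is an integral base polytope. By Lemma 2.1, the lifted sums are joined by $kP$-steps inside this intersection.

For each step $(y,y')$, apply Lemma 2.2 $k-1$ times. This gives decompositions of $y$ and $y'$ with $k-1$ bases in common. Since $\pi(y)=\pi(y')$, these decompositions have the same image under $\pi$.

Any two decompositions of a fixed $y$ are connected by symmetric exchanges of $M$. Each such exchange projects to the identity or to a move as in Lemma 5.2. The two original sequences are therefore linked by symmetric exchanges and their inverses. This proves the first assertion.

Now let $G$ be a graph on $\{1,\dots,n\}$ and let $\mathfrak c\in\mathbb Z_{>0}^n$. The toric ring $\mathcal B(\mathfrak c,G)$ of [HS1] is generated by the products of edges of $G$ that have maximum degree subject to the exponent bound $\mathfrak c$.

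Replace each vertex $i$ by $c_i$ copies, and join two copies when the original vertices are adjacent. The generators are exactly the images of the vertex sets of maximum matchings of this new graph. These vertex sets are the bases of its matching matroid [EF].

That matroid is strongly base orderable. Indeed, the symmetric difference of two maximum matchings consists of cycles and paths of even length, and one may switch along any subset of the paths. So the first assertion applies and proves [HS2, Conjecture 1.3]. ∎

This last application uses only the strongly base orderable case and is independent of Section 4.

## 6. The limit of the method

Property $(S_2)$ fails for some binary matroids. Let $H$ be $AG(3,2)\subset\mathbb F_2^4$ with one point $g$ removed. Choose $e\in H$, and let $f$ be the third point on the line through $e$ and $g$.

Every nonempty $X\subseteq H$ has $|X|\le2r(X)-1$, so $H+e$ and $H+f$ are sums of two bases. In $AG(3,2)$ the complement of a basis is a basis. Hence, if $H=I\sqcup B$ with $B$ a basis, then $I$ spans a hyperplane that misses $g$. That hyperplane contains $e$ or $f$, so the instance has no solution.

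Our argument therefore does not settle the quadratic conjecture for all matroids. By Theorem B, what remains is exactly the case of three bases.
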